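\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}

\newcommand{\bG}{{\mathbf G}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\SL}{{\rm SL}}

\title{On the representations of $p$-adic groups in the cohomology of arithmetic groups below the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\bG$ be a simply connected, absolutely almost simple group over a global field $F$, of $F$-rank $r$. We prove that, for arbitrary coefficients, the groups $\bG(F_v)$ act trivially on the completed cohomology of $\bG$ in all degrees $i<r$. In particular, the only system of mod $p$ Hecke eigenvalues in these degrees is that of the trivial representation. Over a number field we show that the $p$-adically completed homology is a finitely generated $\Z_p$-module for $i<r$, and even for $i<2r$ if there are infinitely many units. For $\SL_n$ it equals the stable completed homology of Calegari and Emerton for $i\le n-2$.
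\end{abstract}

\begin{center}{\bf Introduction}\end{center}

Let $F$ be a global field and let $S$ be a finite non-empty set of places containing the Archimedean ones. Let $\cO_S$ be the ring of $S$-integers and $\A$ the ring of adeles away from $S$. Let $\bG$ be a simply connected, absolutely almost simple group over $F$, of $F$-rank $r\ge1$, and put $G_v=\bG(F_v)$. A set $\Sigma$ of places outside $S$ gives a decomposition $\bG(\A)=G_\Sigma\times G^\Sigma$. Fix a compact open subgroup $K^\Sigma\subset G^\Sigma$, the tame level, and put $\Gamma_K=\bG(F)\cap KK^\Sigma$ for compact open subgroups $K\subset G_\Sigma$. For an abelian group $L$ the completed cohomology
$$\wH^i_\Sigma(L)=\varinjlim_K H^i(\Gamma_K,L)$$
is a smooth representation of $G_\Sigma$. For $L$ of characteristic $p$ these spaces are the main arithmetic source of mod $p$ representations of $p$-adic groups. A basic problem is to decide which representations occur in them, and in which degrees.

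For $L={\mathbb C}$ only the trivial representation occurs in low degrees \cite{Bo,BW,LS,BS}. The proofs rest on unitarity. At a finite place, for instance, the irreducible representations with cohomology are the special representations ${\rm Sp}_J$, i.e.\ the constituents of $C^\infty(G_v/P,{\mathbb C})$ for $P$ a minimal parabolic subgroup. Among these only the trivial and the Steinberg representation are unitary (\cite{BW}, ch.\ X, XI). Grosse-Kl\"onne \cite{GK} showed, for split classical groups, that the ${\rm Sp}_J$ remain irreducible when $L$ is a field of the residual characteristic. For such $L$ unitarity is not available, and all the ${\rm Sp}_J$ appear in the cohomology of the boundary strata already in degree $0$. Our first result (Theorem \ref{trivial}) says that nevertheless no non-trivial representation, special, supersingular or otherwise, occurs below the rank.\\

{\bf Theorem A:} {\it For $i<r$ the group $G_\Sigma$ acts trivially on $\wH^i_\Sigma(L)$, for every $\Sigma$, every tame level and every abelian group $L$.}\\

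The proof uses a small part of the Tits building of $\bG$ over $F$, namely the complex $Y_K$ of those simplices which are $v$-adically close to the faces of one fixed chamber $c$. The key observation is that every neighbourhood of $c$ contains a whole apartment. It implies that the shrinking system of the $Y_K$ is as highly connected as the building itself (Proposition \ref{sandwich}). Hence, for $i<r$, the group $\wH^i_{\{v\}}(L)$ embeds into the limit of the equivariant cohomology groups of the $Y_K$. On the other hand, the unipotent radicals attached to the simplices of $Y_K$ all come close to containing the highest root group. This forces that group to act unipotently, and triviality follows.

At finite level we obtain (Corollary \ref{hecke}):\\

{\bf Corollary B:} {\it Let $v\notin S$, let $K\subset G_v$ be hyperspecial and let $L$ be a ring in which the residue characteristic of $v$ is invertible. For $i<r$ and every Hecke operator $T=[KgK]$ we have $(T-\deg T)^{i+1}=0$ on $H^i(\Gamma_K,L)$.}\\

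For example, for congruence subgroups of $\SL_n$ over any number field, every mod $p$ Hecke eigenclass of degree at most $n-2$ has the eigenvalues of the constant function.

Now let $F$ be a number field, assume that $S$ contains no place above $p$, and let $\Sigma$ be the set of places above $p$. The completed homology $\wH_i=\varprojlim_KH_i(\Gamma_K,\Z_p)$ is a finitely generated module over an Iwasawa algebra. Calegari and Emerton conjecture that it has large codimension below the middle range of degrees \cite{CE1}. In low degrees we prove that it is as small as possible (Theorem \ref{finite}, Corollary \ref{growth}).\\

{\bf Theorem C:} {\it Put $\rho=r$ if $\cO_S^\times$ is finite and $\rho=2r$ otherwise. For $i<\rho$ the $\Z_p$-module $\wH_i$ is finitely generated, and $G_\Sigma$ acts trivially on it. The dimension of $H^i(\Gamma_K,\Fp)$ is the same for all sufficiently small uniform $K$.}\\

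If $\bG$ is split and $|S|\le2$, for example over the integers of $\Q$ or of a quadratic field, then $\rho$ is the full $S$-rank $\sum_{v\in S}{\rm rank}_{F_v}\bG$. To reach $2r$ we take the join of the complexes attached to two opposite chambers. Some of its stabilizers are reductive, and for them central units replace unipotent elements. We arrange that all these units point in the same direction in the Lie algebra modulo $p$. A single localization of the Iwasawa algebra then kills the homology of all stabilizers.

For $\SL_n$ we can identify the groups in question (Theorem \ref{stable}).\\

{\bf Theorem D:} {\it At full tame level the map $\wH_i(\SL_n)\to\wH_i(\SL_{n+1})$ is bijective for $i\le n-2$ and surjective for $i=n-1$.}\\

Thus Calegari's description of stable completed homology in terms of $K$-theory \cite{Ca} is valid for all $n\ge i+2$.

In degree $1$, Theorems A and C follow from the centrality of the congruence kernel \cite{BMS,Se,Ra}, and our use of units is inspired by Serre's treatment of $\SL_2$. In higher degrees the closest earlier result is that of Calegari and Emerton \cite{CE2}. They proved finiteness, stability and triviality of the Hecke action for $\SL_n(\Z)$ when $n$ is sufficiently large in terms of $i$. For stable results with coefficients prime to the level see \cite{Ch}. Ab\'ert, Bergeron, Fr\c{a}czyk and Gaboriau \cite{ABFG} showed that below the $\Q$-rank the mod $p$ Betti numbers of principal congruence subgroups grow sublinearly in the index. Like us, they exploit the unipotent normal subgroups of the stabilizers in the Tits building. Pan \cite{Pan} bounds the Gelfand--Kirillov dimension of the rational completed cohomology of Hilbert modular varieties below the middle degree. A doubled Tits building is used for general linear groups over infinite fields in \cite{GKRW}. To our knowledge, triviality and finiteness with torsion coefficients in degrees $i\ge2$ were previously known only in such stable ranges.

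\tableofcontents

\section{Apartments near a chamber}

This section contains the facts on buildings which we need. Proposition \ref{sandwich} enters the proofs of Theorems \ref{trivial} and \ref{finite}. Lemma \ref{pairs} is needed only for the latter.

Let ${\mathcal T}$ be the Tits building of $\bG$ over $F$, a simplicial complex of dimension $r-1$. Its simplices $\sigma$ correspond to the proper parabolic $F$-subgroups $\bP_\sigma$, and we write $\bN_\sigma$ for the unipotent radical of $\bP_\sigma$. Let $\Delta$ be the set of simple relative roots. The faces of a chamber $c$ are denoted by $c_J$, for $J\subset\Delta$, so that $c_\emptyset=c$ and $c_\Delta$ is the empty simplex. We write $\bP_J$ and $\bN_J$ for the groups attached to $c_J$. If $c^-$ is a chamber opposite to $c$, then $c_J^-$ denotes its face opposite to $c_J$. We write $\bP_J^-$ and $\bN_J^-$ for the groups attached to $c_J^-$, and $\bM_J=\bP_J\cap\bP_J^-$.

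In this section $\Sigma$ is finite and non-empty, $F_\Sigma=\prod_{v\in\Sigma}F_v$, and $K,K',K_0,\ldots$ are compact open subgroups of $G_\Sigma$. The simplices of type $J$ form the subset $(\bG/\bP_J)(F)$ of the $G_\Sigma$-space $(\bG/\bP_J)(F_\Sigma)$. The map $\bN_J^-\to\bG/\bP_J$, $n\mapsto nc_J$, is an open immersion defined over $F$. Consequently:
\begin{gather}\label{cell}
\begin{array}{l}(\bN_J^-(F_\Sigma)\cap K)c_J\mbox{ is open in }(\bG/\bP_J)(F_\Sigma),\\
\mbox{and its set of $F$-rational points is }(\bN_J^-(F)\cap K)c_J.\end{array}
\end{gather}

{\bf Definition:} Let $Y_K(c)$ be the set of simplices of ${\mathcal T}$ which lie in $Kc_J$ for some $J$. It is a subcomplex of ${\mathcal T}$ containing $c$, and it is stable under $\bG(F)\cap K$. For $g\in\bG(F)$ we have $gY_K(c)=Y_{gKg^{-1}}(gc)$.

\begin{lem}\label{union} Let $Z$ be the union of a non-empty family of apartments of ${\mathcal T}$ which all contain the same chamber $d$. Then $Z$ is $(r-2)$-connected.
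\end{lem}

{\sc Proof:} We repeat the proof of the Solomon--Tits theorem (\cite{AB}, section 4.12). Let $Z_m$ be the union of the closed chambers of $Z$ at gallery distance at most $m$ from $d$. Let $e$ be a chamber of $Z$ at distance $m\ge1$, and let $w$ be the Weyl distance from $d$ to $e$.

A face $\tau$ of $e$ lies in another chamber of ${\mathcal T}$ at distance at most $m$ if and only if $e$ is not the projection of $d$ to $\tau$. This happens if and only if $\tau$ lies in an $s$-panel of $e$ with $\ell(ws)<\ell(w)$. The projection of $d$ to such a panel belongs to every apartment containing $d$ and $e$, hence to $Z_{m-1}$.

So $Z_m$ arises from $Z_{m-1}$ by attaching $(r-1)$-simplices independently of each other, each along a non-empty union of its panels. Such a union is contractible or is the whole boundary. Up to homotopy, $Z$ therefore arises from the simplex $Z_0$ by attaching cells of dimension $r-1$.\hfill$\Box$

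\begin{lem}\label{small} For every $K$ there is an apartment $A$ which contains $c$ and is contained in $Y_K(c)$.
\end{lem}

{\sc Proof:} Let $A_0$ be any apartment containing $c$. To be opposite to a given chamber is a non-empty Zariski open condition on $\bG/\bP_\emptyset$, and the $F$-points of this variety are dense. Hence there is a chamber $d$ opposite to all chambers of $A_0$. These chambers are then of the form $n_1c,\ldots,n_kc$ with $n_j\in\bN_d(F)$.

Choose an $F$-cocharacter $\lambda$ of the centre of $\bP_c\cap\bP_d$ which has positive weights on the Lie algebra of $\bN_d$. Choose $a\in F^\times$ with $|a|_v<1$ for all $v\in\Sigma$, and put $t=\lambda(a)$. Then $t$ fixes $c$, and $t^mn_jt^{-m}\to1$ in $G_\Sigma$ as $m\to\infty$. The chambers of $t^mA_0$ are the $t^mn_jt^{-m}c$. Thus $A=t^mA_0$ works for large $m$.\hfill$\Box$

\begin{pro}\label{sandwich} For every $K$ there are $K'\subset K$ and an $(r-2)$-connected subcomplex $Z$ of ${\mathcal T}$ with
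$$Y_{K'}(c)\subset Z\subset Y_K(c).$$
\end{pro}

{\sc Proof:} Take $A$ as in Lemma \ref{small} and let $c^-$ be the chamber of $A$ opposite to $c$. Put
$$Z=\bigcup_{n\in\bN_\emptyset^-(F)\cap K}nA.$$
All these apartments contain $c^-$, so $Z$ is $(r-2)$-connected by Lemma \ref{union}. Since $Y_K(c)$ contains $A$ and is stable under $\bG(F)\cap K$, it contains $Z$.

By the first statement in (\ref{cell}) there is $K'\subset K$ with $K'c_J\subset(\bN_J^-(F_\Sigma)\cap K)c_J$ for all $J$. By the second statement every simplex of $Y_{K'}(c)$ has the form $nc_J$ with $n\in\bN_J^-(F)\cap K$. As $\bN_J^-\subset\bN_\emptyset^-$, it lies in $Z$.\hfill$\Box$

\begin{lem}\label{pairs} Let $c,c^-$ be opposite chambers and let $K_0$ be given. If $K$ is small enough, then every simplex $(\sigma,\sigma')$ of the join $Y_K(c)*Y_K(c^-)$ has the form $(gc_J,gc^-_{J'})$ with $g\in\bG(F)\cap K_0$ and $J\cap J'\ne\Delta$.
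\end{lem}

{\sc Proof:} Apply (\ref{cell}) to $c^-$ and then to $c$. We find $K_1\subset K_0$ with $K_1c^-_{J'}\subset(\bN_{J'}(F_\Sigma)\cap K_0)c^-_{J'}$ for all $J'$. For small $K\subset K_1$ we have $Kc_J\subset(\bN_J^-(F_\Sigma)\cap K_1)c_J$ for all $J$.

Then $\sigma=nc_J$ for some $J$ and some $n\in\bN_J^-(F)\cap K_1$. The simplex $n^{-1}\sigma'$ lies in some $K_1c^-_{J'}$, so it equals $n'c^-_{J'}$ with $n'\in\bN_{J'}(F)\cap K_0$. As $n'$ fixes $c$ we can take $g=nn'$. Finally $J\cap J'\ne\Delta$, because $\sigma$ and $\sigma'$ are not both empty.\hfill$\Box$

\section{The action on completed cohomology}
\label{secaction}

We use the following standard facts. The group $\bG(F)$ is dense in $\bG(\A)$ (\cite{Ma}, II.6.8), and the same holds for split unipotent $F$-groups. For $v\notin S$ the group $G_v$ is perfect (\cite{Ma}, I.1.5.6 and I.2.3.1), and each of its proper open subgroups is compact (a theorem of Tits, see \cite{Pr}).

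Let $\Sigma$ be arbitrary and put $\Gamma=\bG(F)\cap G_\Sigma K^\Sigma$. This group has dense image in $G_\Sigma$. For a $\Gamma$-module $W$, the $\Gamma$-action on $W^\infty=\bigcup_KW^{\Gamma_K}$ therefore extends uniquely to a smooth $G_\Sigma$-action, and $(W^\infty)^K=W^{\Gamma_K}$. The functor $W\mapsto W^\infty$ is right adjoint to restriction, which is exact, so it preserves injectives. Applying it to an injective resolution of $L$ we get a complex $C$ of smooth $G_\Sigma$-modules with
\begin{gather}\label{complex}
H^i(C)=\wH^i_\Sigma(L),\qquad H^i(K,C)=H^i(\Gamma_K,L),\qquad H^i(G_\Sigma,C)=H^i(\Gamma,L)
\end{gather}
(compare \cite{Hi}). The elements of $\Gamma$ act on $\wH^i_\Sigma(L)$ by conjugation. The middle formula gives a spectral sequence
\begin{gather}\label{hs}
E_2^{a,b}=H^a(K,\wH^b_\Sigma(L))\Longrightarrow H^{a+b}(\Gamma_K,L).
\end{gather}
It is equivariant for the Hecke operators $[KgK]$, since these act on the functor of $K$-invariants.

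Until Theorem \ref{trivial} we take $\Sigma=\{v\}$. Fix a chamber $c$ and write $Y_K=Y_K(c)$. Fix a maximal $F$-split torus in $\bP_\emptyset$. The relative root system is irreducible. Let $\theta$ be its highest root and $\bU_\theta$ the corresponding root group.

For $J\ne\Delta$ choose a cocharacter $\lambda_J$ of the torus with $\langle\alpha,\lambda_J\rangle=0$ for $\alpha\in J$ and $\langle\alpha,\lambda_J\rangle>0$ for $\alpha\in\Delta-J$. Then $\langle\theta,\lambda_J\rangle$ is positive, and it is the largest value of $\lambda_J$ on a root. Let $\bZ_J$ be generated by the root groups on which this value is attained. It is a split unipotent $F$-group which contains $\bU_\theta$, is central in $\bN_J$ and is normal in $\bP_J$. For $\sigma=gc_J$ with $g\in\bG(F)$ put $\bZ_\sigma=g\bZ_Jg^{-1}$.

\begin{lem}\label{unip} Let $V$ be a smooth $G_v$-module and let $m\ge1$. Suppose that $(u_1-1)\cdots(u_m-1)V=0$ for all $u_1,\ldots,u_m\in\bU_\theta(F_v)$. Then $G_v$ acts trivially on $V$.
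\end{lem}

{\sc Proof:} A vector fixed by $\bU_\theta(F_v)$ has an open and non-compact stabilizer, so it is fixed by $G_v$. This settles the case $m=1$. For $m>1$ it shows that $V/V^{G_v}$ satisfies the hypothesis with $m-1$, hence is trivial by induction. For $x\in V$ the map $g\mapsto gx-x$ is then a homomorphism $G_v\to V^{G_v}$. It vanishes because $G_v$ is perfect.\hfill$\Box$\\

The equivariant cohomology $H^*_{\Gamma_K}(Y_K,L)$ is the hypercohomology of $\Gamma_K$ with coefficients in the simplicial cochain complex $C^\bullet(Y_K,L)$. For $K'\subset K$ there are restriction maps from the pair $(\Gamma_K,Y_K)$ to the pair $(\Gamma_{K'},Y_{K'})$.

\begin{pro}\label{inject} For $i<r$ the natural map
$$\wH^i_{\{v\}}(L)\longrightarrow\varinjlim_KH^i_{\Gamma_K}(Y_K,L)$$
is injective.
\end{pro}

{\sc Proof:} Let $\overline{C}{}^\bullet_K$ be the quotient of $C^\bullet(Y_K,L)$ by the constants in degree $0$. Its cohomology is the reduced cohomology $\overline{H}{}^*(Y_K,L)$. By the long exact sequence it suffices to show that $\varinjlim_KH^{i-1}(\Gamma_K,\overline{C}{}^\bullet_K)=0$.

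Filtered colimits are exact, so this group is computed by a spectral sequence with terms
$$\varinjlim_KH^a(\Gamma_K,\overline{H}{}^b(Y_K,L)),\qquad a+b=i-1.$$
Here $b\le r-2$. For $K'$ and $Z$ as in Proposition \ref{sandwich}, the map $\overline{H}{}^b(Y_K,L)\to\overline{H}{}^b(Y_{K'},L)$ factors through $\overline{H}{}^b(Z,L)=0$. Hence all these terms vanish.\hfill$\Box$

\begin{pro}\label{nilp} Let $\Omega$ be a subgroup of $\Gamma\cap\bU_\theta(F)$ which normalizes $K$. Let $i\ge0$ and $m=(i+1)^2$. Then $(u_1-1)\cdots(u_m-1)$ annihilates $H^i_{\Gamma_K}(Y_K,L)$, for all $u_1,\ldots,u_m\in\Omega$.
\end{pro}

{\sc Proof:} The group $\Omega$ normalizes $\Gamma_K$ and fixes $c$, so it preserves $Y_K$. Thus $\Omega\Gamma_K/\Gamma_K$ acts on the spectral sequence
$$E_1^{a,b}=H^b(\Gamma_K,C^a(Y_K,L))=\prod_\sigma H^b(\Gamma_{K,\sigma},L)\Longrightarrow H^{a+b}_{\Gamma_K}(Y_K,L).$$
Here $\sigma$ runs through representatives of the $\Gamma_K$-orbits of $a$-simplices, and $\Gamma_{K,\sigma}=\Gamma_K\cap\bP_\sigma(F)$. No orientation characters appear, since the action preserves types.

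{\it Claim: For $u\in\Omega$ and $\sigma\in Y_K$ the coset $u\Gamma_K$ contains an element $u_\sigma$ of $\bZ_\sigma(F)$.}

Write $\sigma=kc_J$ with $k\in K$. As $\bZ_J$ is normal in $\bP_J$ and contains $u$, we have $kuk^{-1}\in\bZ_\sigma(F_v)$. As $u$ normalizes $K$, we have $kuk^{-1}\in uK$. So the open set $uK\times K^{\{v\}}$ meets $\bZ_\sigma(\A)$. By strong approximation it meets $\bZ_\sigma(F)$, which proves the claim.

Now $u$ acts on $E_1^{a,b}$ in the same way as $u_\sigma$, and $u_\sigma$ fixes $\sigma$. Hence $u$ preserves every $\Gamma_K$-orbit of simplices, and it acts on the factor $H^b(\Gamma_{K,\sigma},L)$ through conjugation by $u_\sigma$.

Consider the normal subgroup $N=\Gamma_K\cap\bN_\sigma(F)$ of $\Gamma_{K,\sigma}$. Conjugation by $u_\sigma$ is trivial on $N$, because $\bZ_\sigma$ is central in $\bN_\sigma$. It is trivial on $\Gamma_{K,\sigma}/N$, because $u_\sigma\in\bN_\sigma(F)$. It is therefore trivial on the $b+1$ graded pieces of the Hochschild--Serre filtration of $H^b(\Gamma_{K,\sigma},L)$. This filtration does not depend on $u$, so any product of $b+1$ factors $u_j-1$ annihilates $E_1^{a,b}$. In total degree $i$ there are at most $i+1$ terms, and each has $b\le i$.\hfill$\Box$

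\begin{satz}\label{trivial} Let $\Sigma$ be any set of places outside $S$. For $i<r$ the group $G_\Sigma$ acts trivially on $\wH^i_\Sigma(L)$.
\end{satz}

{\sc Proof:} First let $\Sigma=\{v\}$. Let $m=(i+1)^2$ and $u_1,\ldots,u_m\in\Gamma\cap\bU_\theta(F)$. These elements generate a subgroup $\Omega$ with compact closure in $G_v$. Hence the $K$ normalized by $\Omega$ form a basis of neighbourhoods of $1$. The injection of Proposition \ref{inject} is $\Omega$-equivariant, so Proposition \ref{nilp} shows that $(u_1-1)\cdots(u_m-1)$ annihilates $\wH^i_{\{v\}}(L)$. The group $\Gamma\cap\bU_\theta(F)$ is dense in $\bU_\theta(F_v)$ and the action is smooth. So the same holds for all $u_j\in\bU_\theta(F_v)$, and Lemma \ref{unip} applies.

For general $\Sigma$ and $v\in\Sigma$, the $G_v$-module $\wH^i_\Sigma(L)$ is a colimit of modules $\wH^i_{\{v\}}(L)$ for shrinking tame levels. So each $G_v$ acts trivially. These groups generate a dense subgroup of $G_\Sigma$, and the action is smooth.\hfill$\Box$

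\begin{kor}\label{hecke} Let $\Sigma=\{v\}$ and $i<r$. Let $L$ be a ring in which the residue characteristic $\ell$ of $v$ is invertible.\\
(a) For pro-$\ell$ open subgroups $K'\subset K$ of $G_v$ the restriction map $H^i(\Gamma_K,L)\to H^i(\Gamma_{K'},L)$ is bijective.\\
(b) If $K$ is hyperspecial and $T=[KgK]$, then $(T-\deg T)^{i+1}=0$ on $H^i(\Gamma_K,L)$, where $\deg T=|KgK/K|$.
\end{kor}

{\sc Proof:} (a) The sequence (\ref{hs}) degenerates and identifies both groups with $\wH^i_{\{v\}}(L)$.

(b) By (\ref{hs}) and Theorem \ref{trivial} it suffices to show that $T$ acts as $\deg T$ on $H^*(K,W)$, for every $L$-module $W$ with trivial $G_v$-action. Let $\cO_v$, $\varpi$, $k_v$ be the valuation ring, a uniformizer and the residue field of $F_v$. By the Cartan decomposition we may assume $g=\lambda(\varpi)$, for a cocharacter $\lambda$ of the reductive $\cO_v$-model defining $K$. Let $\bM$ be the centralizer of $\lambda$ in this model.

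Put $K'=K\cap gKg^{-1}$. The operator $T$ is pullback along $K'\to K$, $x\mapsto g^{-1}xg$, followed by corestriction. The image of $K'$ modulo $\varpi$ is a parabolic subgroup with Levi factor $\bM(k_v)$. So both $K'$ and its subgroup $\bM(\cO_v)$ are extensions of $\bM(k_v)$ by pro-$\ell$ groups, and $H^*(K',W)\to H^*(\bM(\cO_v),W)$ is bijective. On $\bM(\cO_v)$ conjugation by $g$ is the identity. Hence our pullback equals restriction, and $T$ is multiplication by $[K:K']=\deg T$.\hfill$\Box$\\

{\bf Remarks:} (a) For $\SL_n$ over $\Z$ the range $i\le n-2$ in Theorem \ref{trivial} cannot be enlarged. The Eisenstein cocycles \cite{Scz} give classes in degree $n-1$ which are not invariant.

(b) Let $L$ be a field, let $\Sigma=\{v\}$ and let $\pi$ be a smooth $L$-representation of $G_v$. Adjunction gives a spectral sequence
$${\rm Ext}^a_{G_v}(\pi,\wH^b_{\{v\}}(L))\Longrightarrow H^{a+b}(\Gamma,{\rm Hom}_L(\pi,L)).$$
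Take $\pi={\rm Sp}_J$. By Theorem \ref{trivial}, in total degree less than $r$ only extensions of ${\rm Sp}_J$ by trivial representations contribute. These are among the extension groups asked about at the end of \cite{GK}. We do not compute them here.

\section{Localization of the Iwasawa algebra}

{\it For the rest of the paper $F$ is a number field and $S$ contains no place above $p$.} In this section $\Sigma$ is the set of all places above $p$.

Let ${\mathfrak g}$ be the Lie algebra of $\bG$, viewed as a $\Q$-vector space, and let $d$ be its dimension. The Lie algebra of $G_\Sigma$ is ${\mathfrak g}_p={\mathfrak g}\otimes_\Q\Q_p$. Let $\fL\subset{\mathfrak g}_p$ be a $\Z_p$-lattice with $[\fL,\fL]\subset p^2\fL$, so small that $K_0=\exp\fL$ is a uniform open subgroup of $G_\Sigma$. The Iwasawa algebra $\Lambda=\Fp[[K_0]]$ is a complete local noetherian domain. Its graded ring with respect to the maximal ideal is the symmetric algebra of $\fL/p\fL$ (\cite{DDMS}, Theorem 7.24).

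The torsion free $S$-arithmetic group $\Gamma_0=\Gamma_{K_0}$ has a finite free resolution \cite{BoS} and is dense in $K_0$. By Shapiro's lemma,
$$M_i:=\varprojlim_KH_i(\Gamma_K,\Fp)=H_i(\Gamma_0,\Lambda),$$
where $\Gamma_0$ acts on $\Lambda$ by right multiplication. This is a finitely generated left $\Lambda$-module, dual to $\wH^i_\Sigma(\Fp)$. For $K\subset K_0$ the Shapiro isomorphism $H_i(\Gamma_K,\Fp[[K]])\cong H_i(\Gamma_0,\Lambda)$ factors through $H_i(\Gamma_K,\Lambda)$. Hence
\begin{gather}\label{surj}
H_i(\Gamma_K,\Lambda)\longrightarrow M_i\quad\mbox{ is surjective.}
\end{gather}

{\bf Definition:} Write a non-zero $X\in{\mathfrak g}_p$ as $p^aX_0$ with $X_0\in\fL-p\fL$. The {\it direction} of $X$ is the line in $\fL/p\fL$ spanned by the class of $X_0$. For $0\ne x\in\fL/p\fL$ let ${\mathcal S}_x$ be the set of non-zero elements of $\Lambda$ whose principal symbol is a scalar multiple of a power of $x$.\\

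The direction is a locally constant function of $X$, invariant under $\Q_p^\times$ and under ${\rm Ad}(K_0)$. For $a\ge0$ we have $\exp(p^aX_0)-1=(\exp(X_0)-1)^{p^a}$ in $\Lambda$. Therefore, for $1\ne z\in K_0$:
\begin{gather}\label{dir}
\mbox{if }\log z\mbox{ has direction }\Fp x,\mbox{ then }z-1\in{\mathcal S}_x.
\end{gather}

The next lemma is the usual microlocalization of a filtered ring, cf.\ \cite{LvO}.

\begin{lem}\label{ore} ${\mathcal S}_x$ is a left and right Ore set. The localization $\Lambda_x$ is noetherian and flat over $\Lambda$. For a finitely generated $\Lambda$-module $M$ we have $\Lambda_x\otimes_\Lambda M=0$ if and only if $x$ acts nilpotently on ${\rm gr}\,M$.
\end{lem}

{\sc Proof:} The support of ${\rm gr}\,M$ does not depend on the choice of a good filtration. In a short exact sequence, the support of the middle term is the union of the other two. So the class of $M$ such that $x$ is nilpotent on ${\rm gr}\,M$ is closed under submodules, quotients and extensions.

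A cyclic module $\Lambda/I$ lies in this class if and only if $I$ meets ${\mathcal S}_x$. Hence $M$ lies in it if and only if each element of $M$ is killed by an element of ${\mathcal S}_x$. For $M=\Lambda/\Lambda s$ with $s\in{\mathcal S}_x$ this is the left Ore condition, and the right one follows by symmetry. The remaining statements are general properties of Ore localizations.\hfill$\Box$

\begin{lem}\label{solv} Let $K\subset K_0$, let $\bN$ be a unipotent $F$-subgroup of $\bG$ and put $N=\Gamma_K\cap\bN(F)$. Let $z\in\Gamma_K$ normalize $N$, and assume $\langle z\rangle\cap N=1$ and $z-1\in{\mathcal S}_x$. Then $H_*(\langle z\rangle N,\Lambda_x)=0$.
\end{lem}

{\sc Proof:} We first show that $H_j(N,\Lambda)=0$ for $j>0$. Homology commutes with directed unions, so it suffices to prove this for finitely generated subgroups $N'\subset N$. Choose a Mal'cev basis $n_1,\ldots,n_m$ of $N'$. Thus the groups $N_k=\langle n_1,\ldots,n_k\rangle$ form a central series with infinite cyclic quotients. The $\log n_k$ are linearly independent in ${\mathfrak g}$ over $\Q$, hence in ${\mathfrak g}_p$ over $\Q_p$.

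Let $\overline{N}_k$ be the closure of $N_k$ in $K_0$. We claim that $H_*(N_k,\Lambda)$ is $\Fp[[K_0/\overline{N}_k]]$, placed in degree $0$. This is clear for $k=0$. By the linear independence, the group $n_{k+1}^{\Z_p}$ acts freely on $K_0/\overline{N}_k$ from the right. So $n_{k+1}-1$ is injective on $\Fp[[K_0/\overline{N}_k]]$, with cokernel $\Fp[[K_0/\overline{N}_{k+1}]]$. The Hochschild--Serre spectral sequence now gives the claim for $k+1$.

By flatness, $H_*(N,\Lambda_x)$ is a quotient $Q$ of the left module $\Lambda_x$, placed in degree $0$. The homology of $\langle z\rangle N$ consists of the kernel and the cokernel of right multiplication by $z-1$ on $Q$. This endomorphism is surjective, because $z-1$ is a unit in $\Lambda_x$. As $Q$ is noetherian, it is bijective.\hfill$\Box$\\

Suppose now that $\cO_S^\times$ is infinite, and choose $\varepsilon\in\cO_S^\times$ of infinite order with $\varepsilon\equiv1\bmod p^2$. Its $p$-adic logarithm $e\in F\otimes_\Q\Q_p$ is non-zero at every place above $p$, hence invertible.

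\begin{lem}\label{align} The lattice $\fL$ and a basis $x_1,\ldots,x_d$ of $\fL/p\fL$ can be chosen with the following property. For every $j$ there are opposite chambers $c,c^-$ and, for all $J\ne\Delta$, non-trivial $F$-cocharacters $\mu_J$ of the centre of $\bM_J$, such that $d\mu_J(e)\in{\mathfrak g}_p$ has direction $\Fp x_j$.
\end{lem}

{\sc Proof:} The $\bG(F)$-conjugates of ${\rm Lie}\,\bU_\theta$ span a non-zero ideal of ${\mathfrak g}$, hence all of ${\mathfrak g}$. Choose a $\Q$-basis $X_1,\ldots,X_d$ of ${\mathfrak g}$ such that each $X_j$ lies in one of these conjugates. Then $eX_1,\ldots,eX_d$ is a $\Q_p$-basis of ${\mathfrak g}_p$. Let $\fL$ be spanned by the $p^meX_j$, for a large $m$, and let $x_j$ be the class of $p^meX_j$.

Fix $j$. Choose the chamber $c$ and the split torus of section \ref{secaction} in such a way that $X_j\in{\rm Lie}\,\bU_\theta$. Let $c'$ be the chamber opposite to $c$ in the apartment of this torus. Put $u=\exp(p^{-k}X_j)\in\bU_\theta(F)$, $c^-=uc'$ and $\mu_J=u\lambda_Ju^{-1}$. As $u$ fixes $c$, the cocharacter $\mu_J$ is central in the group $\bM_J$ attached to $(c,c^-)$. We compute
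$$d\mu_J(e)={\rm Ad}(u)\,d\lambda_J(e)=d\lambda_J(e)-p^{-k}\langle\theta,\lambda_J\rangle\,eX_j.$$
The integers $\langle\theta,\lambda_J\rangle$ are non-zero. For large $k$ all these vectors therefore have the direction of $eX_j$.\hfill$\Box$

\begin{satz}\label{finite} Put $\rho=r$ if $\cO_S^\times$ is finite and $\rho=2r$ otherwise. For $i<\rho$ the group $\wH^i_\Sigma(\Fp)$ is finite, and $\wH_i$ is a finitely generated $\Z_p$-module. The group $G_\Sigma$ acts trivially on both.
\end{satz}

{\sc Proof:} {\it Step 1.} It suffices to show that $M_i$ is finite. Indeed, $\wH_i$ is a compact $\Z_p$-module and $\wH_i/p\wH_i$ embeds into $M_i$, so Nakayama's lemma gives finite generation. The group $G_\Sigma$ has no proper open subgroup of finite index. Hence it acts trivially on the finite groups $\wH^i_\Sigma(\Fp)$ and $\wH_i/p^k\wH_i$.

For $i<r$, Theorem \ref{trivial} says that $K_0$ acts trivially on the finitely generated $\Lambda$-module $M_i$, which is therefore finite. From now on let $\cO_S^\times$ be infinite and $i<2r$. Choose $\fL$ as in Lemma \ref{align}. If every $x_j$ acts nilpotently on ${\rm gr}\,M_i$, then $M_i$ is finite. So we fix $x=x_j$, and by Lemma \ref{ore} we have to show that $\Lambda_x\otimes_\Lambda M_i=0$. With the chambers of Lemma \ref{align} put
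$${\mathcal Y}_K=Y_K(c)*Y_K(c^-).$$
We only consider $K\subset K_0$ which are small enough for Lemma \ref{pairs}.

{\it Step 2. The stabilizer $H\subset\Gamma_K$ of any simplex of ${\mathcal Y}_K$ satisfies $H_*(H,\Lambda_x)=0$.}

Write the simplex as $(gc_J,gc^-_{J'})$ with $g\in\bG(F)\cap K_0$, and put $I=J\cap J'\ne\Delta$. We have $\bP_J\cap\bP^-_{J'}=\bM_I\ltimes\bN$ for a unipotent $F$-group $\bN$, possibly trivial. Put $N=\Gamma_K\cap g\bN(F)g^{-1}$. Then $N$ is normal in $H$, and $H/N$ embeds into $g\bM_I(F)g^{-1}$.

Since $\varepsilon$ is a unit outside $S$, the element $g\mu_I(\varepsilon)g^{-1}$ lies in a compact subgroup of $\bG(\A)$. Hence some power $z=g\mu_I(\varepsilon^a)g^{-1}$ with $a\ge1$ lies in $\Gamma_K$, and thus in $H$. Its image in $H/N$ is central and of infinite order, so $\langle z\rangle N$ is normal in $H$.

The vector $\log z=a\,{\rm Ad}(g)\,d\mu_I(e)$ has direction $\Fp x$, whatever the value of $a$. By (\ref{dir}) and Lemma \ref{solv} we get $H_*(\langle z\rangle N,\Lambda_x)=0$. The Hochschild--Serre spectral sequence gives the assertion.

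{\it Step 3.} Stabilizers fix their simplices pointwise. So Step 2 and Shapiro's lemma show that the hyperhomology of $\Gamma_K$ with coefficients in $\Lambda_x\otimes C_\bullet({\mathcal Y}_K,\Fp)$ vanishes. Let $\overline{C}{}^K_\bullet$ be the kernel of the augmentation $C_\bullet({\mathcal Y}_K,\Fp)\to\Fp$. We obtain isomorphisms
$$H_i(\Gamma_K,\Lambda_x)\cong H_{i-1}(\Gamma_K,\Lambda_x\otimes\overline{C}{}^K_\bullet),$$
compatible with inclusions $K'\subset K$. The right hand side has a natural filtration with $i$ graded pieces. They are subquotients of the groups
$$H_a(\Gamma_K,\Lambda_x\otimes\overline{H}_b({\mathcal Y}_K,\Fp)),\qquad a+b=i-1\le2r-2.$$

The join of two $(r-2)$-connected complexes is $(2r-2)$-connected. Applying Proposition \ref{sandwich} to $c$ and to $c^-$, we therefore find a chain $K_1\supset K_2\supset\cdots\supset K_{2r}$ such that each inclusion ${\mathcal Y}_{K_{m+1}}\subset{\mathcal Y}_{K_m}$ is zero on $\overline{H}_b$ for $b\le2r-2$. Each of the maps
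$$H_i(\Gamma_{K_{m+1}},\Lambda_x)\longrightarrow H_i(\Gamma_{K_m},\Lambda_x)$$
is then zero on the graded pieces. There are $2r-1\ge i$ such maps, so their composite is zero. In particular the map
$$H_i(\Gamma_{K_{2r}},\Lambda_x)\longrightarrow H_i(\Gamma_0,\Lambda_x)=\Lambda_x\otimes_\Lambda M_i$$
is zero. By (\ref{surj}) and flatness it is surjective. Hence $\Lambda_x\otimes_\Lambda M_i=0$.\hfill$\Box$

\begin{kor}\label{growth} For $i<\rho$ and all sufficiently small uniform open subgroups $K\subset G_\Sigma$ we have
$$\dim H^i(\Gamma_K,\Fp)=\sum_{b=0}^i\binom{d}{i-b}\dim\wH^b_\Sigma(\Fp).$$
\end{kor}

{\sc Proof:} For $b<\rho$ the terms of (\ref{hs}) are $H^a(K,\Fp)\otimes\wH^b_\Sigma(\Fp)$, and $H^a(K,\Fp)$ has dimension $\binom{d}{a}$ by \cite{Laz}. The groups $\wH^b_\Sigma(\Fp)$ with $b<\rho$ are finite, so for small $K$ all their elements come from $H^b(\Gamma_K,\Fp)$. By multiplicativity, all differentials starting in the rows $b<\rho$ vanish. These include all differentials which start or end in total degree $i$.\hfill$\Box$

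\section{Stability for special linear groups}

Let $n\ge2$. Let $C_n$ be the complex (\ref{complex}) for $\bG=\SL_n$, for $L=\Fp$ and for $\Sigma$ the set of all places outside $S$. Put
$${\mathcal G}_n=\SL_n(\A),\qquad{\mathcal K}_n=\prod_{v\notin S,\ v\nmid p}\SL_n(\cO_v).$$
Passing to the limit over the level at $p$ in (\ref{complex}), we see that $H^i({\mathcal K}_n,C_n)$ is the mod $p$ cohomology completed at $p$, with the full tame level ${\mathcal K}_n$. We write $\wH_i(\SL_n)$ for the corresponding completed homology with coefficients in $\Z_p$.

Call a map of complexes {\it $m$-connected} if it is bijective on cohomology in degrees less than $m$ and injective in degree $m$. Equivalently, its fibre has no cohomology in degrees at most $m$.

\begin{lem}\label{base} Let $(H',H)$ be one of the pairs
$$(\SL_{n+1}(F),\SL_n(F)),\qquad({\mathcal G}_{n+1},{\mathcal G}_n),\qquad({\mathcal K}_{n+1},{\mathcal K}_n).$$
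For every $\Fp$-vector space $W$ with trivial action, $R\Gamma(H',W)\to R\Gamma(H,W)$ is $n$-connected.
\end{lem}

{\sc Proof:} Let $R$ be a commutative algebra of stable rank one over an infinite field. Then $\SL_n(R)$ is perfect and generated by elementary matrices. By Schlichting's theorem (\cite{Sch}, Theorem 1.1), the map $H_a(\SL_n(R),\Z)\to H_a(\SL_{n+1}(R),\Z)$ is bijective for $a<n$ and surjective for $a=n$. Taking $R=F$ gives the first case.

For the other two pairs, smooth cohomology is computed by continuous cochains \cite{Fu}. For a profinite set $T$ let $R_T$ be the $F$-algebra of continuous maps $T\to\A$. It is a directed union of products over $v$ of rings $C(T,F_v)$ and $C(T,\cO_v)$. In each of these rings a unimodular pair $(a,b)$ admits a locally constant $t$ with values in $\{0,1\}$ such that $a+tb$ is a unit. So $R_T$ has stable rank one.

Let $B_n$ be the complex of sheaves on profinite sets obtained by sheafifying the bar complexes of the groups $C(T,{\mathcal G}_n)=\SL_n(R_T)$. By Schlichting's theorem the cone of $B_n\to B_{n+1}$ has no homology sheaves in degrees at most $n$. The terms of $B_n$ are the free abelian sheaves on the spaces ${\mathcal G}_n^a$. These spaces are disjoint unions of profinite sets, so they have no higher cohomology with discrete coefficients (\cite{Sc}, Lecture III). Hence ${\rm RHom}(B_n,W)$ is the complex of continuous cochains of ${\mathcal G}_n$, and the second case follows.

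In the third case, the kernel of ${\mathcal K}_n\to\prod_v\SL_n(k_v)$ has order prime to $p$. By the K\"unneth formula it suffices to show that $\SL_n({\mathbb F}_q)\to\SL_{n+1}({\mathbb F}_q)$ is bijective on mod $p$ cohomology in degrees at most $n$, whenever $p\nmid q$. By \cite{Fr}, Theorem 12.2, the $p$-completion of $B\SL_n({\mathbb F}_q)$ is the homotopy fixed point space of Frobenius on the $p$-completion of $B{\rm SU}(n)$, compatibly in $n$. The map $B{\rm SU}(n)\to B{\rm SU}(n+1)$ has fibre $S^{2n+1}$. So we even get a bijection in all degrees less than $2n$.\hfill$\Box$

\begin{satz}\label{stable} The restriction map $C_{n+1}\to C_n$ is $(n-1)$-connected. The map $\wH_i(\SL_n)\to\wH_i(\SL_{n+1})$ is bijective for $i\le n-2$ and surjective for $i=n-1$.
\end{satz}

{\sc Proof:} Let $(H',H)$ be $({\mathcal G}_{n+1},{\mathcal G}_n)$ or $({\mathcal K}_{n+1},{\mathcal K}_n)$. We claim that
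\begin{gather}\label{rel}
R\Gamma(H',C_{n+1})\longrightarrow R\Gamma(H,C_{n+1})\quad\mbox{ is $n$-connected.}
\end{gather}
Its fibre is computed by a spectral sequence whose terms are the relative groups $H^a(H',H;H^b(C_{n+1}))$. Let $a+b\le n$. For $a=0$ this group vanishes, since restriction is injective on invariants. For $a>0$ we have $b<n$, so $H^b(C_{n+1})$ is trivial by Theorem \ref{trivial}, and the group vanishes by Lemma \ref{base}. This proves (\ref{rel}).

Let $D$ be the fibre of $C_{n+1}\to C_n$, a complex of smooth ${\mathcal G}_n$-modules. By (\ref{complex}) the composite
$$R\Gamma({\mathcal G}_{n+1},C_{n+1})\longrightarrow R\Gamma({\mathcal G}_n,C_{n+1})\longrightarrow R\Gamma({\mathcal G}_n,C_n)$$
is restriction from $\SL_{n+1}(F)$ to $\SL_n(F)$. It is $n$-connected by Lemma \ref{base}, and so is the first map by (\ref{rel}). Hence the second map is $(n-1)$-connected, that is, $H^j({\mathcal G}_n,D)=0$ for $j\le n-1$.

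Suppose that $H^j(D)\ne0$ for some $j\le n-1$, and take $j$ minimal. Then $H^j(D)^{{\mathcal G}_n}=H^j({\mathcal G}_n,D)=0$. But in the exact sequence
$$H^{j-1}(C_n)\longrightarrow H^j(D)\longrightarrow H^j(C_{n+1})$$
both outer terms are trivial representations, by Theorem \ref{trivial}. So $H^j(D)$ has a non-zero invariant vector. This contradiction proves the first statement.

Together with (\ref{rel}) it shows that $R\Gamma({\mathcal K}_{n+1},C_{n+1})\to R\Gamma({\mathcal K}_n,C_n)$ is $(n-1)$-connected. This is the restriction map on the cohomology completed at $p$, with coefficients in $\Fp$. By d\'evissage the same holds with coefficients in $\Z/p^k$, and then in $\Q_p/\Z_p$. Pontryagin duality gives the second statement.\hfill$\Box$\\

{\bf Question:} Do Theorems \ref{trivial} and \ref{finite} hold in all degrees below the $S$-rank $\sum_{v\in S}{\rm rank}_{F_v}\bG$? Our method needs parabolic $F$-subgroups, so it says nothing about anisotropic groups. It also stops at $2r$, because three chambers in general position in a split group have a finite stabilizer.

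\end{document}
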